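\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand\bR{{\bf R}}
\newcommand\rp{\bR P}
\newcommand\SI{{\bf S}}
\newcommand\SL{{\rm SL}}
\newcommand\PGL{{\rm PGL}}
\newcommand\Aut{{\rm Aut}}
\newcommand\dev{{\bf dev}}
\newcommand\eps{\epsilon}
\newcommand\spn[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\begin{document}
\title[Connected sums of real projective manifolds]
{Stable connected sums of manifolds with flat real projective structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how closed $n$-manifolds modeled on $(\rp^n,\PGL(n+1,\bR))$ can be
combined. For $n\geq 4$, we show that every connected sum of such manifolds
has a real projective structure after one more closed summand is added. The
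new holonomy extends the given ones, in any relative position. The summands
are first joined along flat slits, which creates branching along
$(n-2)$-spheres. We reduce this branching to copies of one standard model,
and show that arbitrarily many copies can be traded for a bounded number.
A self-gluing then removes the branching. As a consequence, every finitely
generated subgroup of $\PGL(n+1,\bR)$ lies in the holonomy group of a closed
real projective $n$-manifold.
\end{abstract}
\maketitle

\section{Introduction}

A {\em real projective structure}\/ on an $n$-manifold $M$ is an atlas with
values in $\rp^n$ and projective changes of coordinates. We work with the
double cover $\SI^n$ of $\rp^n$ and its group of projective automorphisms
$\Aut(\SI^n)=\SL_\pm(n+1,\bR)$. The structure is then given by a
{\em development pair}: an immersion $\dev:\tilde M\to\SI^n$ and a holonomy
homomorphism $h:\pi_1(M)\to\Aut(\SI^n)$ for which it is equivariant. We
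assume $n\geq4$ throughout.

Choi \cite{Ch1} decomposed compact real projective manifolds canonically
into $(n-1)$-convex and concave affine pieces. He also recorded two
questions of Thurston in dimension three: whether projective manifolds split
into geometric pieces, and whether such pieces can be assembled into
projective manifolds. This paper concerns assembly, in higher dimensions,
for the most basic operation, the connected sum.

For flat conformal structures the matter is classical. An inversion
exchanges the two sides of a small round sphere, and so connected sums of
conformally flat manifolds are conformally flat (Kulkarni \cite{Ku}). No
projective map exchanges the two sides of a small convex sphere, and the
projective statement is false. Cooper and Goldman \cite{CG} proved that
$\rp^3\#\rp^3$ has no real projective structure, and asked whether a
connected sum can ever have one. Choi \cite{Ch2} extended their theorem to
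$\rp^n\#\rp^n$. Further obstructions were found by \c{C}oban \cite{Co} and
Ruffoni \cite{Ru}. On the positive side there are the examples of Sullivan
and Thurston \cite{ST}, and quotients of domains of discontinuity of
Schottky and other Anosov groups \cite{GW}. These constructions do not
combine arbitrary given manifolds.

We show that a connected sum operation does exist, provided that one allows
an extra summand. Statements of this form were proved by Taubes \cite{Ta}
for anti-self-dual metrics and by Kapovich \cite{Ka} for conformally flat
$4$-manifolds.

For $g\in\Aut(\SI^n)$, let $H_g$ be $\SI^{n-1}\times\SI^1$ if $\det g=1$,
and the mapping torus of a reflection of $\SI^{n-1}$ otherwise.

\begin{thm}[Main]\label{thm:main}
Let $n\geq4$. Let $X_1,\dots,X_r$ be closed connected real projective
$n$-manifolds with development pairs $(\dev_i,h_i)$, and let
$g_1,\dots,g_s\in\Aut(\SI^n)$, where $r,s\geq0$. Then there is a closed
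smooth $n$-manifold $N$ such that
\[ M=X_1\#\cdots\#X_r\#H_{g_1}\#\cdots\#H_{g_s}\#N \]
admits a real projective structure. Its holonomy restricts to $h_i$ on the
free factor $\pi_1(X_i)$, and sends a generator of $\pi_1(H_{g_l})$ to
$g_l$.
\end{thm}

Here an orientable $X_i$ is oriented by $\dev_i$. Since $\dev_i$ can be
composed with a reflection, every choice of orientations occurs. No
convexity is assumed, and nothing is assumed about the holonomy groups.

\begin{cor}\label{cor:main}
Let $n\geq4$.
\begin{enumerate}
\item The class of connected summands of closed real projective
$n$-manifolds is closed under connected sum. It contains every connected sum
of closed spherical, euclidean and hyperbolic manifolds, and in particular
$\rp^n\#\rp^n$.
\item Every finitely generated subgroup of $\PGL(n+1,\bR)$ is the holonomy
image of a free factor of the fundamental group of a closed real projective
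$n$-manifold. In particular, the holonomy group of such a manifold can be
dense in $\PGL(n+1,\bR)$.
\end{enumerate}
\end{cor}

By \cite{Ch2}, the summand $N$ cannot be omitted. We do not determine its
topology, nor which manifolds occur as summands in general. The proof does
not give the theorem in dimension three, where circles can link.

We start from the familiar operation of cutting two manifolds along a slit
and gluing them crosswise, as is done for branched structures on surfaces
(see \cite{GKM}). Topologically this is a connected sum, but the structure
is branched along the boundary of the slit. The main work is Theorem
\ref{thm:remove}, which removes the branching by a change near the slit and
a finite graph. The steps are as follows.
\begin{itemize}
\item[(i)] Define one compact branched model $Z$, the standard defect
(Section \ref{sec:slits}).
\item[(ii)] Show that a slit whose vertices are joined to great circles can
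be replaced by a bounded number of copies of $Z$ (Section \ref{sec:tori}).
\item[(iii)] Change the interior of $k$ copies of $Z$ so that all branching
lies in at most $K$ copies of $Z$, with $K$ independent of $k$ (Section
\ref{sec:merge}). The point is that $k$ boxes laid end to end form a single
box.
\item[(iv)] Take $k=K+1$, delete the $K$ inner copies, and glue their
boundaries to $K$ of the outer boundaries. This gives an unbranched
substitute for $Z$ (Section \ref{sec:remove}).
\item[(v)] Arrange for all changes to take place inside disjoint balls
(Section \ref{sec:main}).
\end{itemize}
The idea of gluing an inner boundary to an outer one in (iv) comes from
Hirsch's foliation \cite{Hi}.

\section{Slits and standard defects}\label{sec:slits}

In this section we introduce the branched manifolds to be used, and the
operation which joins two flat pieces at the cost of one standard defect.

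An {\em affine patch}\/ is an open hemisphere of $\SI^n$. A {\em $j$-box}\/
is a $j$-dimensional parallelepiped in an affine patch. Any two $j$-boxes
are projectively equivalent. We write $\spn{A}$ for the great sphere spanned
by $A$. To say that a compact set $A\subset\SI^n$ is {\em embedded}\/ in a
manifold will mean that a neighborhood of $A$ is projectively embedded. We
use the same letter for the image. A {\em segment}\/ is an embedded $1$-box,
and a {\em circle}\/ is an embedded great circle.

Suppose that an $(n-1)$-box $D$ is embedded twice, with disjoint images, in
a possibly disconnected projective manifold. To {\em cross-glue}\/ along $D$
is to cut along both images and to glue each side of one to the opposite
side of the other. We call $D$ the {\em slit}, the two resulting discs the
{\em gates}, and their common boundary the {\em rim}. Off the rim, the
result is projective. Let $\Sigma_D$ be the result for two copies of
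$\SI^n$. It is the double cover of $\SI^n$ branched along $\partial D$.

A {\em slit manifold}\/ is a topological manifold with finitely many
disjoint rims and a projective structure on their complement, where each rim
has a neighborhood isomorphic to a neighborhood of the rim of $\Sigma_D$.
Only this neighborhood, and not the whole of the gates, is required to
exist.

Let $Q\subset\spn{D}$ be a box with $D$ in its interior. Then $Q-D$ has two
lifts to $\Sigma_D$, which we call the {\em brims}. Suppose that in a slit
manifold the model neighborhood of a rim extends along both brims.
Cross-gluing along the brims then erases this rim and creates a rim over
$\partial Q$. We call this {\em enlarging the slit}\/ to $Q$.

Use coordinates $(a,b,x)=(a,b,x_1,\dots,x_{n-1})$ on $\bR^{n+1}$, and put
$|x|=\max|x_i|$. On the patch $a=1$, write $t$ for $b$. Define
\begin{align*}
T&=\{\,|x|\leq10\sqrt{a^2+b^2}\,\},\\
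T^j&=T\cap\{x_j=\cdots=x_{n-1}=0\}\qquad(1\leq j\leq n-1),\\
D_0&=\{a=1,\ |t|\leq1/10,\ |x|\leq1,\ x_{n-1}=0\},\\
C&=\{a=1,\ |t|<1/20,\ |x_i|<1/2\hbox{ for }i\leq n-2\}.
\end{align*}
Thus $T$ is a tube about the great circle $T^1$, and $T^j$ is a flat
$j$-dimensional solid torus. The column $C$ passes through the middle of
$D_0$. For $g\in\Aut(\SI^n)$, we call $g(T^j)$ a {\em $j$-ring}\/ and
$g(T^j\cap C)$ its {\em window}.

\begin{defn}
Let $Z$ be the preimage of $T-C$ in $\Sigma_{D_0}$. It is a compact manifold
with the rim in its interior. A {\em standard defect}\/ in a slit manifold
is a copy of $Z$, embedded together with a neighborhood. Standard defects
are always taken to be pairwise disjoint. The {\em free part}\/ is the
complement of the rims and of the chosen standard defects.
\end{defn}

A {\em modification supported in}\/ an open set $U$ replaces a compact
$n$-submanifold of $U$ by a compact slit manifold with the same germ along
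the boundary. We keep the name $U$ for the modified set. An example is
cross-gluing with a {\em fresh sphere}, that is, a new copy of $\SI^n$.

\begin{lem}\label{lem:couple}
Let $R$ be a ring in a great hypersphere $H$, and let $w\notin H$. Let
$P\subset\spn{R,w}$ be a compact set which meets $R$ only in its window.
Then every neighborhood of $R$ includes a set $g(T)$, $g\in\Aut(\SI^n)$,
such that
\[ P\cap R\subset g(D_0)\subset H,\qquad P\cap g(T)\subset g(C). \]
\end{lem}
\begin{proof}
We may assume that $R=T^j$ with window $T^j\cap C$, that
$H=\{x_{n-1}=0\}$, and that $w$ lies on the $x_{n-1}$-axis of $\bR^{n+1}$.
Let $g$ multiply $x_j,\dots,x_{n-1}$ by $\eps>0$. As $\eps\to0$, the set
$g(T)$ shrinks to $R$. The set $g(C)\cap\spn{R,w}$ does not depend on
$\eps$, and it is an open neighborhood of $P\cap R$ in $\spn{R,w}$.
\end{proof}

We apply the lemma as follows. Suppose that $R$ is embedded twice,
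disjointly, in the free part. Suppose that a compact flat piece ends on the
first image from one side of $H$, and another ends on the second image from
the other side. Assume that they meet the images only at these ends, which
correspond to each other, and that the two pieces develop onto $P$.
Cross-glue along $g(D_0)$, with $g(T)$ very thin. This creates one standard
defect, in any prescribed neighborhood of the two images. The two pieces are
now joined through a gate, and {\em their union lies in the free part}. We
call this operation {\em coupling}\/ along $R$. The pieces need not be
connected.

\section{Extending boxes to rings}\label{sec:tori}

We show here that a box extends to a ring if its vertices lie on circles.
The proof lengthens the box into fresh spheres, one direction at a time, and
then closes it up. We deduce that suitable rims can be made standard.

\begin{defn}
An embedded box $Q$ is {\em anchored}\/ if through each vertex there is a
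circle, not tangent to $Q$ and meeting $Q$ only at that vertex, and these
circles are pairwise disjoint. A {\em guy}\/ through a point is an anchored
segment, together with its two circles, which has the point in its interior.
The box $Q$ is {\em guyed}\/ if it satisfies the definition of an anchored
box with guys allowed in place of circles.
\end{defn}

\begin{lem}\label{lem:ring}
There is a constant $c=c(n)$ with the following property. Let $Q$ be a guyed
$j$-box in a projective manifold, $1\leq j\leq n-1$. Let $U$ be a
neighborhood of the union of $\partial Q$ with the guys and circles. Then
there is a modification supported in $U$, whose rims lie in at most $c$
standard defects, after which a $j$-ring is embedded in the free part. Its
window is the interior of $Q$, its embedding agrees with that of $Q$ along
$Q-U$, and the rest of it lies in $U$.
\end{lem}

The ring is $T^j$ once $Q$ is identified with the closure of $T^j\cap C$.
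So a projective identification of two boxes extends to their rings.

\begin{proof}
It suffices to treat anchored boxes. Indeed, the anchored case with $j=1$
turns a guy into a circle by a modification near its ends and its circles.

We use induction on $j$. Identify $Q$ as above, and put $y_i=2x_i$ for $i<j$
and $y_j=20t$, so that $Q=[-1,1]^j$. All fresh spheres are given these same
coordinates.

{\em Opening two facets.} Let $P\subset\spn{Q}$ be an anchored $j$-box in
the free part, with boundary and circles in $U$. Let $F_+,F_-$ be opposite
facets. Narrow $P$ slightly in the $j-1$ directions parallel to them,
obtaining a box $P'$. If $j\geq2$, the facets are anchored. Apply the
induction hypothesis to them, in disjoint neighborhoods of their boundaries
and circles which lie in the free part of $U$ and miss $P'$. We get disjoint
rings $R_\pm\subset\spn{F_\pm}$. Each meets $P'$ exactly in a facet of $P'$,
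and this facet lies in the window. If $j=1$, let $R_\pm$ be the two circles,
with windows about the endpoints.

{\em Lengthening.} Start with $P=Q$, and do the following for
$i=1,\dots,j-1$. Open the two facets on which $y_i$ is constant. Couple each
of $R_\pm$ to its own fresh sphere, so that $P'$ continues in these spheres
as far as $y_i=\pm30$.

The longer box is anchored again. To see this, let $p$ be a new vertex, in
the sphere attached along $R_+$, say. A great circle through $p$ which is
not in $\spn{Q}$ meets $\spn{Q}$ only at $\pm p$. So it misses $R_+$ and
meets the box only at $p$. Generic such circles are disjoint, and we make
the couplings thin enough to miss them.

If all narrowings are slight, we end with an anchored box
\[ [-r_1,r_1]\times\cdots\times[-r_j,r_j],\qquad
r_1,\dots,r_{j-1}>25,\quad r_j\leq1, \]
which includes $Q-U$ and otherwise lies in $U$.

{\em Closing.} Open the facets $y_j=\pm r_j$. Let $\theta$ be the polar
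angle of $(a,b)$, so that these facets lie at angles $\pm\theta_0$. The part
of $T^j$ with $|\theta|\leq\theta_0$ has $|y_i|<21$ for $i<j$, and so lies
in $P'$. Put
\[ \theta_1=2\pi/3,\qquad\theta_2=4\pi/3,\qquad\theta_3=2\pi-\theta_0. \]
For $i=1,2,3$, place the sector
$T^j\cap\{\theta_{i-1}\leq\theta\leq\theta_i\}$ in a fresh sphere $S_i$.
Each sector has angle less than $\pi$. Put $R_0=R_+$ and $R_3=R_-$. We need
rings $R_1,R_2$ whose windows include the cross-sections of $T^j$ at
$\theta_1,\theta_2$, such that $R_{i-1}\cap R_i=\emptyset$ for each $i$. For
$j=1$, generic great circles through the two points will do.

For $j\geq2$, let $L=\{a=b=0\}$, and let $H_i$ be the great hypersphere
through $L$ at angle $\theta_i$. Choose $w_1,w_2\in L-\spn{Q}$ with
$w_1\neq\pm w_2$. For $i=1,2$, let $R_i\subset H_i$ consist of the rays
through the nonzero vectors
\[ (\rho\cos\theta_i,\rho\sin\theta_i,x_1,\dots,x_{j-1},0,\dots,0)+sw_i,
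\qquad |x|\leq300\sqrt{\rho^2+\eps^2s^2}. \]
This is a $j$-ring. Its window $\{\rho=1,\ |x|<15,\ |\eps s|<1/20\}$
includes the cross-section. Consecutive $H_i$ meet only in $L$. For small
$\eps$, the sets $R_1\cap L$ and $R_2\cap L$ are close to $\pm w_1$ and
$\pm w_2$, while $R_0,R_3\subset\spn{Q}$. Hence consecutive rings are
disjoint.

In both cases the $i$-th sector meets $R_{i-1}$ and $R_i$ only at its two
ends. Couple $P'$ to $S_1$ along $R_0$, $S_1$ to $S_2$ along $R_1$, $S_2$ to
$S_3$ along $R_2$, and $S_3$ to $P'$ along $R_3$. This embeds $T^j$ as
required. We used the induction hypothesis at most $2j$ times and made
$2j+2$ couplings, which gives the bound.
\end{proof}

We call a rim {\em guyed}\/ if it has a pair of brims in the free part, and
through each outer vertex of each brim there is a transverse guy or circle.
These are required to lie in the free part, to be pairwise disjoint, and to
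meet the brims only at their own vertices.

\begin{lem}\label{lem:standard}
A guyed rim can be replaced by at most $2c+1$ standard defects. The
modification is supported in any given neighborhood of the union of the rim,
the brims, the guys and the circles.
\end{lem}
\begin{proof}
Let the brims be the lifts of $Q-D$, and identify $Q$ with the closure of
$T^{n-1}\cap C$. For each brim, take a small neighborhood $U$ of the union
of $\partial Q$ with the guys and circles. Choose these two neighborhoods
disjoint and in the free part.

Attach to $U$ an abstract copy of a neighborhood of $Q$, and apply Lemma
\ref{lem:ring} there. Since the modification is supported in $U$, it can be
carried out in the given manifold. Both brims then extend to embeddings of
$T^{n-1}-D$, and we enlarge the slit to $D_0$.

The two copies of the compact set $T^{n-1}-C$ miss all other rims and
defects. Multiplying $x_{n-1}$ by a small number preserves $C$ and $D_0$,
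and carries $T-C$ into a small neighborhood of $T^{n-1}-C$. So the new rim
lies in a standard defect.
\end{proof}

\section{Merging standard defects}\label{sec:merge}

This section is central to the paper. We prove the following.

\begin{prop}\label{prop:merge}
There is a constant $K=K(n)\geq n$ such that, for every $k\geq n$, the
disjoint union of $k$ copies $Z_1,\dots,Z_k$ of $Z$ has a modification,
supported in its interior, whose rims lie in at most $K$ standard defects.
\end{prop}

We wish to lay the $k$ slits end to end. For this we first lay their facets
end to end, and so on down to segments through their vertices. The segments
will be lined up in fresh spheres, which they reach through auxiliary slits.
The auxiliary slits have to be merged as well. We place them around the tube
$T$ so that they serve one another.

Away from the gates, $Z$ consists of two {\em sheets}, each a copy of
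$T-(C\cup D_0)$. Until the last step we work in each sheet separately, with
the same choices.

\subsection*{Screens}
For $j\in{\bf Z}/8$, let $A_j$ be the patch obtained from $\{a=1\}$ by
rotating the $(a,b)$-plane through $j\pi/4$. Its coordinates are related to
those of $A_{j+1}$ by
\[ (t,x)\longmapsto\Bigl(\frac{t-1}{t+1},\ \frac{\sqrt2\,x}{t+1}\Bigr). \]
So the hyperplane $t=\pm2/3$ of $A_j$ is the hyperplane $t=\mp1/5$ of
$A_{j\pm1}$, and on it $x$ is multiplied by $3\sqrt2/5<0.85$.

Place an $(n-1)$-box in each of the hyperplanes $t=\pm1/5$ of each $A_j$,
and in each of the hyperplanes $t=\pm3/20$ of $A_0$. We call these $18$
boxes {\em screens}. In its {\em home patch} $A_j$, the $i$-th screen is
centered at $x=0$ and has half-widths
\[ 3+i\delta,\quad3-i\delta,\quad3,\ \dots,\ 3, \]
where $\delta>0$ is small. The last half-width is $3$, as $n\geq4$. We also
use the box $Q_0=\frac{11}{10}D_0$, with home patch $A_0$.

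For a vertex $p$ of one of these boxes, consider the line $p+sv$ in the home
patch. Here $v=\partial_t$ for a screen, and
$v=\partial_t+\partial_{x_{n-1}}$ for $Q_0$. Follow the line in both
directions until it meets another box.
\begin{itemize}
\item A line from a screen of $A_j$ misses the other boxes of $A_j$, by the
choice of half-widths. It ends at $t=\pm2/3$, at interior points of screens
of $A_{j\pm1}$.
\item A line from $Q_0$ ends at interior points of the screens $t=\pm3/20$.
\end{itemize}
These segments lie in the interior of the sheet. They are pairwise disjoint,
since the vectors of half-widths are not proportional, and since
$|x_1|=11/10$ on the lines from $Q_0$.

The screens thus form nine pairs. Each pair receives the lines from one
{\em source}, which is either $Q_0$ or the set of screens of one $A_j$. In
the patch of the source, the two screens of the pair are boxes with the same
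last edge vector $u$. For each pair, perturb $u$ slightly, keeping it
parallel to the screens. By general position we may then assume:
\begin{equation}\label{eqn:generic}
\hbox{for the vertices $p$ of one source, the planes $p+\bR u+\bR v$ are
distinct.}
\end{equation}
The earlier properties are open, and so they persist.

\subsection*{Spheres and guys}
For each screen $Q$, let $D_Q$ be a slightly smaller concentric box which
has the endpoints of the arriving lines in its interior. Take {\em one}\/
fresh sphere $S_Q$, with the coordinates of the patch of the source of $Q$.
For $m=1,\dots,k$, cross-glue the copy of $D_Q$ in $Z_m$ to
$D_Q+mu\subset S_Q$, using the translation by $mu$. The boxes $Q+mu$ form a
single long box in $S_Q$. We also put $D_{Q_0}=D_0$.

The line through $p$ in $Z_m$ now continues at both ends into fresh spheres,
where it is $p+mu+sv$. Let $\sigma_{p,m}$ be its part with $|s|\leq11/10$.
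The points with $|s|\geq9/10$ lie in the fresh spheres. By
(\ref{eqn:generic}), these segments are pairwise disjoint. We choose three
kinds of circles in the fresh spheres.
\begin{enumerate}
\item For each $p$, take the great circle through the points
$p+v+m(u+\eta_pv)$, $m\in\bR$, in the sphere at the positive end. In the
sphere at the negative end, take its translate by $u-2v$. The numbers
$\eta_p>0$ are distinct and very small compared with $1/k$.
\item Through each point $s=\pm9/10$ of each $\sigma_{p,m}$, take a generic
circle in the hyperplane parallel to the screen.
\item Through each vertex of each long box, take a generic circle transverse
to the box.
\end{enumerate}
The circles (1) in one sphere come from lines in distinct parallel planes,
and they have distinct points at infinity. So they are disjoint. They miss
the long box since $\eta_p$ is small. By general position, all the circles
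are pairwise disjoint, and they meet the segments and the long boxes only
where prescribed. The part $|s|\leq9/10$ of $\sigma_{p,m}$, with its circles
(2), is a guy $\gamma_{p,m}$ through the copy of $p$ in $Z_m$.

\subsection*{Rows}
Fix one of the boxes $Q$, with edge vectors $f_1,\dots,f_{n-1}$ in its home
patch. Let $\tau_0,\tau_1,\dots,\tau_{n-2}$ be the translations of that
patch by $2v,f_1,\dots,f_{n-2}$. If $Q=Q_0$, let $\tau_{n-1}$ be the
translation by $f_{n-1}$. If $Q$ is a screen, let $\tau_{n-1}$ be the
translation by $u$ in the patch of its source. On the hyperplane of $Q$ this
also acts as translation by $f_{n-1}$.

In all cases $\tau_{i-1}$ commutes with $\tau_i$. The only case to check is
$i=n-1$ for a screen. There both maps fix $a$ and $b$, and add to $x$ a
linear function of $(a,b)$.

By an {\em $i$-face}\/ we mean a face of $Q$ with edge directions
$f_1,\dots,f_i$. For $i\geq1$, an $i$-face $\Phi$ has two $(i-1)$-faces,
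$\Phi^-$ and $\Phi^+=\tau_i(\Phi^-)$. Define nonempty intervals of integers
by
\[ I(Q)=[1,k],\qquad I(\Phi^+)=I(\Phi)-\{\max\},\qquad
I(\Phi^-)=I(\Phi)-\{\min\}. \]
Choose small numbers $0<\eps_1<\cdots<\eps_{n-1}$. For an $i$-face $\Phi$
with $i\geq1$, let $\Phi'$ be $\Phi$ narrowed by the factor $1-\eps_i$ in
the directions $f_1,\dots,f_{i-1}$. We require that $D_Q$ lie in the
interior of $Q'$. The {\em row}\/ of $\Phi$ is the $i$-box
\[ \Phi^*=\bigcup_{m\in I(\Phi)}\tau_i^m(\Phi'). \]
The row $p^*$ of a vertex $p$ is the convex hull of the segments
$\tau_0^m(p+[-\frac9{10},\frac9{10}]v)$, $m\in I(p)$.

We reserve guys for the rows in advance. A vertex $p$ lies in a unique chain
of faces $p=\Phi_0\subset\cdots\subset\Phi_{n-1}=Q$. For $i\geq1$, let $m$
be the single element of $I(\Phi_i)-I(\Phi_{i-1})$. Then $\Phi_i^*$ has a
vertex in its $m$-th piece, corresponding to a point near $p$ in $Z_m$.
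Displace $\gamma_{p,m}$ slightly so that it passes through this point, and
reserve it for $\Phi_i^*$. No guy is reserved twice, and none with
$m\in I(p)$ is reserved. In the same way, displace the circles (3) to the
vertices of $Q^*\subset S_Q$. For small $\eps_i$, all disjointness is
preserved. Every modification below is made thin enough to miss the
segments, guys and circles that are still to be used.

We claim that each row can be embedded in the free part as a guyed box, so
that near $\tau_i^m(\Phi')$ the embedding is $\tau_i^{-m}$ followed by the
inclusion in $Z_m$. At the junctions the row passes through gates. For a
vertex, the condition is imposed only near the points $\tau_0^m(p)$. For
$\Phi=Q$, the row is understood to be cut along the slits
$\tau_{n-1}^m(D_Q)$. The modifications for $\Phi$ will be supported near the
copies of $\partial\Phi$, and near the segments, guys and circles belonging
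to its vertices.

For a vertex $p$, couple its two circles (1) by the translation by $u-2v$.
Choose the window to contain the points where $\sigma_{p,m}$ crosses the
first circle, for $m,m+1\in I(p)$. All these segments lie in one plane with
the circle, so that Lemma \ref{lem:couple} applies. The point $s=1+m\eta_p$
of $\sigma_{p,m}$ is joined to the point $s=-1+m\eta_p$ of $\sigma_{p,m+1}$.
Thus one coupling makes all the junctions. Discard the unused tips of the
segments and the circles (2) at the joined ends. Then $p^*$ is embedded, and
it is anchored by the two remaining circles (2).

Now let $\Phi$ be an $i$-face, $i\geq1$, and suppose that the rows of
$\Phi^\pm$ are embedded. Extend them to disjoint rings by Lemma
\ref{lem:ring}. For $i\geq2$, the two end facets of $\Phi'$ lie in the
interiors of $(\Phi^\pm)'$, as $\eps_i>\eps_{i-1}$. Hence all the
modifications so far can be kept away from the copies of $\Phi'$. For $i=1$
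the same holds, since they take place in the fresh spheres.

It follows that the rings meet the copies of $\Phi'$ only in end facets,
which lie in the windows. The first ring meets the positive ends for
$m\in I(\Phi^+)$, and the second meets the negative ends for
$m\in I(\Phi^-)$. Developed along either ring, these copies lie in the span
of the ring and one further point.

Since $\tau_{i-1}$ and $\tau_i$ commute, the map $\tau_{i-1}\tau_i^{-1}$
carries $(\Phi^+)^*$ onto $(\Phi^-)^*$. It identifies a neighborhood of the
positive end in $Z_m$ with a neighborhood of the negative end in $Z_{m+1}$
by
\[ \tau_{i-1}^{-m-1}\,(\tau_{i-1}\tau_i^{-1})\,\tau_{i-1}^m=\tau_i^{-1}. \]
Couple the two rings by this map. Again one coupling makes all the
junctions, and $\Phi^*$ is embedded. It is guyed by its reserved guys. This
proves the claim. Each face has cost at most $c+1$ standard defects.

\begin{proof}[Proof of Proposition \ref{prop:merge}]
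Carry out the construction for every box in both sheets. Each row $Q^*$ is
now present twice. For $Q_0$ it appears once in each sheet. For a screen it
appears once in the sheet and once in $S_Q$. The two copies are cross-glued,
by the identity in the coordinates of $Q^*$, along the $k$ slits
$\tau_{n-1}^m(D_Q)$.

The convex hull $D^*$ of these slits is a box in the interior of $Q^*$.
Cross-glue also along the $k-1$ gaps between consecutive slits. This
replaces the $k$ rims by a single rim over $\partial D^*$. Its brims are the
two copies of $Q^*-D^*$, and it is guyed by the reserved guys and the
circles (3).

We are left with $1+2\cdot18$ guyed rims, whose brims and guys are disjoint,
and a number of standard defects bounded in terms of $n$. Apply Lemma
\ref{lem:standard} to these rims. All the changes took place in the
interiors of the $Z_m$ and in fresh spheres.
\end{proof}

\section{Removing the branching}\label{sec:remove}

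We now use the fact that the inner and outer defects in Proposition
\ref{prop:merge} are copies of the same model.

\begin{prop}\label{prop:W}
There is a compact real projective manifold $W$, without rims, whose germ
along the boundary is isomorphic to that of $Z$.
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:merge} with $k=K+1$. We obtain a compact slit
manifold $Y$ with boundary $\partial Z_1\cup\cdots\cup\partial Z_{K+1}$.
After adding disjoint copies of $\Sigma_{D_0}$ if necessary, its rims lie in
exactly $K$ standard defects $Z'_1,\dots,Z'_K$, all in the interior.

Delete the interiors of the $Z'_m$. What remains has no rims. Along
$\partial Z'_m$ it looks like the outside of $Z$ in $\Sigma_{D_0}$, and
along $\partial Z_m$ it looks like the inside. So gluing $\partial Z'_m$ to
$\partial Z_m$ for $m\leq K$ gives a real projective manifold. It is
compact, and its boundary is $\partial Z_{K+1}$, with the original germ.
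\end{proof}

\begin{thm}\label{thm:remove}
A guyed rim can be removed, without creating any other rim, by a
modification supported in any given neighborhood of the union of the rim,
the brims, the guys and the circles.
\end{thm}
\begin{proof}
Apply Lemma \ref{lem:standard}, and replace each resulting standard defect
by a copy of $W$.
\end{proof}

\section{The proof of the Main Theorem}\label{sec:main}

A closed real projective manifold need not contain a circle. We supply
circles by attaching fresh spheres along a system of boxes which catch each
other's guys. We arrange that each box is hit from one side only. This will
allow us to enclose the modifications in disjoint balls.

Given a family of disjoint embedded $(n-1)$-boxes, call a segment through a
point $x$ {\em stopped}\/ if $x$ is interior to it, its endpoints are
interior points of boxes, it is transverse to the boxes, and it meets them
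nowhere else, except possibly at $x$.

\begin{lem}\label{lem:stop}
In a closed real projective manifold $X$ there is a finite family of
disjoint embedded $(n-1)$-boxes such that a stopped segment passes through
each vertex and through each point outside the boxes.
\end{lem}
\begin{proof}
Choose finitely many embedded copies of $[-2,2]^{n-1}\times[-4,4]$ whose
cores $(-1,1)^n$ cover $X$. We treat them in turn. Perturb the current one,
keeping the covering property, so that its vertical direction is transverse
to the boxes already chosen.

For each $y\in[-1,1]^{n-1}$, some point of $\{y\}\times(2,3)$ then lies off
those boxes, and so does a small horizontal box centered at that point. The
interiors of finitely many such boxes project onto a cover of
$[-1,1]^{n-1}$. We make them disjoint by giving them slightly different
heights. Do the same at heights in $(-3,-2)$.

In the end every point $x$ has an open set of directions in which the line
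through $x$, inside one of the charts, meets a box on both sides. Let $x$ be
a vertex or a point outside the boxes. A generic such line is transverse to
all boxes and misses their boundaries, except possibly at $x$. Stop it at
the first box on each side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be the disjoint union of $X_1,\dots,X_r$ and of copies
$S_0,\dots,S_s$ of $\SI^n$. Choose boxes in $X$ by Lemma \ref{lem:stop}.
Next choose finitely many pairs of points, each pair with a projective
identification of neighborhoods:
\begin{itemize}
\item for each $i$, a point of $X_i$ and its image in $S_0$ under a branch
of $\dev_i$;
\item for each $l\geq1$, two points of $S_l$ and their images in $S_0$ under
the identity and under $g_l$ respectively.
\end{itemize}
Generic such points are distinct and lie outside the boxes. Fix stopped
segments through them and through all vertices. By general position we may
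take the segments to be disjoint.

{\em Making the boxes one-sided.} Replace each box by two parallel copies,
at distance $\delta^2$ on either side of it. Stretch one copy by $1+\delta$
and $1-\delta$ in the first two edge directions, and the other by $1-\delta$
and $1+\delta$. Call the side of each copy which faces away from its twin
the {\em front}.

Move the chosen segments slightly so that they pass through the new
vertices. Such a segment crosses the hyperplane of the twin within
$O(\delta^2)$ of the vertex. The distance from the vertex to the twin is of
order $\delta$, so the segment misses the twin there. Thus, for small
$\delta$, we have stopped segments through all vertices and all chosen
points, and {\em each of them ends on fronts}. A further perturbation makes
them disjoint.

Put very small corresponding boxes at the chosen pairs of points, transverse
to the segments there. Their vertices also have disjoint stopped segments
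which end on fronts, and no other segment meets them.

{\em The slit manifold.} Inside each box $Q$, take a slightly smaller
concentric box $D$. Cross-glue along $D$ for each chosen pair. Cross-glue
each remaining $D$ to its own fresh sphere, and call the gate on its front
side the {\em front gate}. For the chosen pairs, call either gate the front
gate. Let $Y$ be the resulting closed slit manifold.

Prolong the segments a little into the fresh spheres, and anchor them by
generic circles which miss the boxes $Q$. Through the vertices of the boxes
in the fresh spheres, take generic transverse circles. Every rim is now
guyed. All these guys and circles are disjoint, and they cross only front
gates.

{\em Enclosing the rims in balls.} For each slit, take a thin smooth convex
ball $B$ with $Q$ in its interior, embedded twice. Take also a smooth convex
disc $E$ in the interior of $D$, which has the crossing points of the guys
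in its interior. The part of the two copies of $B$ which lies over $E$ and
adjoins the front gate is a tube $E\times[0,1]$ in $Y$. Let $V$ be the
closure of the rest of the two copies. It includes the rim and the brims in
its interior. If the balls are thin, each guy or vertex circle meets the set
$V$ of its own rim in one arc, and it misses the other sets $V$.

Let $Y_0$ be the complement of the interiors of the sets $V$, with corners
rounded. It is obtained from $X$ and the fresh spheres by deleting two balls
for each slit and attaching a $1$-handle between the two new boundary
spheres. Hence $Y_0$ is diffeomorphic to
\[ P=X_1\#\cdots\#X_r\#H_{g_1}\#\cdots\#H_{g_s} \]
with one open ball deleted for each slit. By the choice of the
identifications, its holonomy is the one prescribed in the theorem.

In $P$, form the union of each deleted closed ball with the parts of its
guys and circles in $Y_0$. These unions are disjoint, and each is a ball
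with a finite graph attached. The fundamental group of each is generated by
circles, and by arcs returning to the ball, which lie in the fresh spheres.
A fresh sphere with $B$ deleted is a ball, so all these loops are
null-homotopic in $P$.

Since $n\geq4$, homotopic embeddings of a finite graph in $P$ are ambient
isotopic, by general position. Therefore the unions lie in the interiors of
disjoint smooth balls. Let $P_0\subset Y_0$ be the complement of the
interiors of these balls. Then $Y-P_0$ is a disjoint union of open sets, one
for each rim. Each is bounded by a single sphere and includes the rim with
its brims, guys and circles.

Apply Theorem \ref{thm:remove} in each of these sets, and let $M$ be the
component of the result which includes $P_0$. It is a closed real projective
manifold. It is obtained from $P_0$ by attaching a separate compact manifold
along each boundary sphere. Thus $M=P\#N$, where $N$ is the connected sum of
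these manifolds capped off by balls. The structure on $P_0$ has not changed,
and $\pi_1(P_0)=\pi_1(P)$. So the holonomy is as claimed.
\end{proof}

\section{The proof of Corollary \ref{cor:main}}

For (1), suppose that $P_1\#N_1$ and $P_2\#N_2$ are real projective. By the
Main Theorem, so is $P_1\#P_2\#N_1\#N_2\#N$ for some $N$. Manifolds of
constant curvature are real projective, which gives the second sentence.

For (2), lift generators of the subgroup to elements $g_1,\dots,g_s$ of
$\Aut(\SI^n)$, and apply the Main Theorem with $r=0$. For a dense example,
take the image of $\SL_\pm(n+1,{\bf Z}[1/2])$. This group is finitely
generated. Its closure contains all real elementary matrices and a
reflection, and so it is dense. \qed

\end{document}
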